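\documentclass[oneside,english]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newcommand{\at}{\mathbin{@}}
\newcommand{\Aut}{\mathrm{Aut}(\mathsf T)}
\newcommand{\Lv}{\mathsf L}

\begin{document}
\title{Sharp volume growth of Grigorchuk groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the growth function of the first Grigorchuk group is equivalent to $\exp(R^{\alpha_0})$, where $\alpha_0=\log 2/\log\lambda_0\approx0.7674$ and $\lambda_0$ is the positive root of $X^3-X^2-2X-4$. We also find, up to equivalence, the growth of a continuum of groups $G_\omega$, including those given by periodic strings with three letters. For every $G_\omega$ of intermediate growth we determine the logarithm of the growth function up to a factor $O(\log R\log\log R)$.
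\end{abstract}
\maketitle

\section{Introduction}

For a group $\Gamma$ with a finite generating set $S$, let $|g|$ denote the word length and let $v_\Gamma(R)$ be the number of elements with $|g|\le R$. Two growth functions are equivalent, $v\simeq v'$, if $v(R)\le v'(CR)$ and $v'(R)\le v(CR)$ for some $C$ and all large $R$. The class of $v_\Gamma$ is independent of $S$.

Grigorchuk \cite{Gri84} attached a group $G_\omega$ to each string $\omega\in\{\mathbf 0,\mathbf 1,\mathbf 2\}^\infty$. He proved that its growth is neither polynomial nor exponential unless $\omega$ is eventually constant, and that it is torsion when each letter occurs infinitely often. The string $(\mathbf{012})^\infty$ gives the first Grigorchuk group $G$ of \cite{Gri80}.

Let $\lambda_0\approx2.4675$ be the positive root of $X^3-X^2-2X-4$ and put $\alpha_0=\log2/\log\lambda_0$. Bartholdi \cite{Bar98} and Muchnik and Pak \cite{MP} showed that $v_G(R)\le\exp(CR^{\alpha_0})$. Grigorchuk's lower bound, with exponent $1/2$, was raised slightly by Leonov \cite{Leo}, Bartholdi \cite{Bar01} and Brieussel \cite{Bri}. Bartholdi and Erschler \cite{BE1} proved that a permutational wreath extension of $G$ has growth $\simeq\exp(R^{\alpha_0})$. For $G$ itself, Erschler and Zheng \cite{EZ} used random walks with non-trivial Poisson boundary to obtain
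\[
v_G(R)\ge\exp(c_\epsilon R^{\alpha_0-\epsilon})\quad\text{for every }\epsilon>0 .
\]
Whether $\epsilon$ can be removed is recorded as an open problem in \cite{Gri26}. We show that it can.

\begin{theorem}\label{A}
There is a constant $C$ such that the first Grigorchuk group satisfies
\[
\exp(R^{\alpha_0}/C)\le v_G(R)\le\exp(CR^{\alpha_0})\qquad\text{for all }R\ge1 .
\]
\end{theorem}

We turn to general strings. As in \cite{EZ}, set
\[
M_{\mathbf 0}=\begin{bmatrix}2&0&1\\0&2&1\\0&0&1\end{bmatrix},\quad
M_{\mathbf 1}=\begin{bmatrix}2&1&0\\0&1&0\\0&1&2\end{bmatrix},\quad
M_{\mathbf 2}=\begin{bmatrix}1&0&0\\1&2&0\\1&0&2\end{bmatrix},
\]
and let $L_n$ be the sum of the entries of $M_{\omega_0}\cdots M_{\omega_{n-1}}$. Then $2L_n\le L_{n+1}\le3L_n$. A \emph{run} of a word is a maximal block of equal consecutive letters. Let $D_n$ be the least integer $D\ge3$ such that every subword of $\omega_0\ldots\omega_{n-1}$ with at least $D$ runs contains all three letters. The lengths of the runs play no role in this definition, and always $D_n\le\max\{3,n+1\}$.

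\begin{theorem}\label{B}
There is an absolute constant $C$ such that for every $\omega$ that is not eventually constant and every $n$,
\[
\frac{2^n}{C D_n}\le\log v_{G_\omega}(L_n)\le C\,2^n\log D_n .
\]
In particular, $\log v_{G_\omega}(L_n)\asymp2^n$ whenever $(D_n)$ is bounded.
\end{theorem}

The corresponding lower bound in \cite{EZ} loses a factor $R^\epsilon$ in $\log v_{G_\omega}(R)$, and it assumes that $\mathbf{201}$ or $\mathbf{211}$ occurs in $\omega$ with bounded gaps. Theorem \ref{B} loses at most a factor $\log R$ and needs no such assumption. Thus it gives the lower and upper volume exponents of all the groups $G_\omega$ of intermediate growth (Corollary \ref{exponents}). The next two statements are sharp forms of the other growth theorems of \cite{EZ}.

\begin{theorem}\label{C}
Let $\omega$ have period $q$ and contain all three letters. Let $\lambda$ be the spectral radius of $M_{\omega_0}\cdots M_{\omega_{q-1}}$. Then $v_{G_\omega}(R)\simeq\exp(R^{\alpha})$ with $\alpha=q\log2/\log\lambda$.
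\end{theorem}

\begin{theorem}\label{D}
Let $f$ be an unbounded non-decreasing function with $\log f(R)=o(R)$ and $f(2R)\le f(R)^2\le f(\lambda_0R)$ for large $R$. Then $v_{G_\omega}\simeq f$ for some torsion Grigorchuk group $G_\omega$.
\end{theorem}

Examples are $\exp(R^\alpha)$ with $\alpha_0\le\alpha<1$ and $\exp(R/\log R)$. Bartholdi and Erschler \cite{BE2} realized these functions by wreath extensions of the groups $G_\omega$. Theorem \ref{D} says that no extension is needed.

\subsection{Sketch of the arguments for the first Grigorchuk group}
We use no random walks. Fix a suitable $s\ne1$ in $G$. For a set $A$ of vertices of level $n$, let $s_A$ act as $s$ below each vertex of $A$ and trivially elsewhere. There are $2^{2^n}$ such elements, so it suffices to show that each has length $O(\lambda_0^n)$.

Two known facts are combined. First, the substitutions of \cite{BE1} show that applying \emph{the same} element below all vertices of level $n$ costs $O(\lambda_0^n)$. Second, by the classical double commutator identity for branch groups (see \cite{Gri00}), a copy of $s$ placed at a vertex of level $k$ is a product of four conjugates of elements from a fixed finite set. The number four does not depend on $k$.

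We apply this identity below all vertices of level $n$ at once. The conjugators are the same everywhere, and only the conjugated elements depend on $A$. So the largest length $\Lambda_n$ of an element $s_A$ satisfies
\[
\Lambda_{n+k}\le4\cdot2^k\Lambda_n+C_k\lambda_0^n .
\]
Since $\lambda_0>2$, we can fix $k$ with $4\cdot 2^k<\lambda_0^k$, and then $\Lambda_n=O(\lambda_0^n)$. A different commutator recursion was used by Bradford \cite{Bra} to bound diameters of quotients of $G$.

For general $\omega$ the ratio $L_{n+k}/L_n$ may be close to $2^k$, and the factor $4$ is too large. We reduce it to $1+O(2^{-k})$ by using conjugates of involutions, one for each edge of a forest on level $k$.

\subsection{Organization of the paper}
Section \ref{prelim} fixes notation and recalls the substitutions. Theorem \ref{A} is proved in Section \ref{first}. Section \ref{main} is independent of Section \ref{first} and contains the construction for general $\omega$. Theorems \ref{B}, \ref{C} and \ref{D} are proved in Section \ref{applications}. The last section lists what remains open.

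\smallskip
\emph{Conventions.} Groups act on the right, $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. The letter $C$ denotes a positive constant that may change from line to line. It is absolute unless $\omega$ or $f$ has been fixed, as in Theorems \ref{C} and \ref{D}. We write $X\asymp Y$ if $X/C\le Y\le CX$.

\section{Preliminaries}\label{prelim}

\subsection{Groups acting on rooted trees}
Let $\mathsf T$ be the rooted binary tree and $\Lv_n=\{0,1\}^n$ its $n$-th level. The section $g_v$ of $g\in\Aut$ is defined by $(vw)\cdot g=(v\cdot g)(w\cdot g_v)$. An automorphism fixing $\Lv_1$ is written $(g_0,g_1)$, and $a$ is the automorphism that changes only the first digit. Let $h\at v$ act as $h$ on the subtree at $v$ and trivially elsewhere. Then
\begin{equation}\label{conj}
(h\at v)^g=h^{g_v}\at(v\cdot g).
\end{equation}

Define injective endomorphisms of $\Aut$ by
\[
\varphi_0(h)=(1,h),\qquad\varphi_1(h)=(h^a,1),\qquad\delta(h)=(h^a,h).
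\]
For $0\le j<2^\ell$ with binary expansion $j=j_0+2j_1+\cdots$, put $\varphi^\ell_j=\varphi_{j_0}\circ\cdots\circ\varphi_{j_{\ell-1}}$. The images of these $2^\ell$ maps are the subgroups $\Aut\at v$, $v\in\Lv_\ell$, and
\[
\delta^\ell(h)=\prod_j\varphi_j^\ell(h).
\]
If $h$ commutes with $a$, the elements $\varphi^\ell_j(h)$ are the elements $h\at v$, $v\in\Lv_\ell$, in some order.

\subsection{Grigorchuk groups}
Let $V=\{1,b,c,d\}$ be the four-group and $F=\langle a\rangle*V$. We call $b,c,d$ the \emph{$V$-letters}. The symbols $\mathbf 0,\mathbf 1,\mathbf 2$ stand for the surjections $V\to\langle a\rangle$ that kill $d,c,b$ respectively. Homomorphisms $\pi_m:F\to\Aut$ are defined by
\[
\pi_m(a)=a,\qquad\pi_m(x)=(\omega_m(x),\pi_{m+1}(x))\quad(x\in V).
\]
Set $G_m=\pi_m(F)$ and $G_\omega=G_0$. Each $G_m$ is transitive on every level. Lengths $|\cdot|$ are always taken in $G_\omega$, with respect to $\{a,b,c,d\}$. Inside a wreath recursion we omit $\pi_m$ when the level is clear.

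Throughout, $\omega$ is not eventually constant, so each $\pi_m$ is injective on $V$. Let $z_m$ be the $V$-letter killed by $\omega_m$. An integer $e\ge1$ is a \emph{break} if $z_{e-1}\ne z_e$.

\subsection{Weights}
Define $p_m$ and $P_m$ by
\[
2^m(p_m(b),p_m(c),p_m(d))=(1,1,1)M_{\omega_0}\cdots M_{\omega_{m-1}},\qquad P_m=p_m(b)+p_m(c)+p_m(d).
\]
Thus $L_m=2^mP_m$ and $p_0\equiv1$. Also $p_{m+1}(z_m)=P_m/2$, and $p_{m+1}(y)=p_m(y)$ for $y\ne z_m$.

Put $t_m(x)=P_m-2p_m(x)$. If $\{x,x',x''\}=\{b,c,d\}$, then
\[
t_m(x)=p_m(x')+p_m(x'')-p_m(x),\qquad 2p_m(x)=t_m(x')+t_m(x'').
\]
Writing $t=t_m(z_m)$, we have for $y\ne z_m$
\begin{equation}\label{slack}
\begin{gathered}
P_{m+1}=P_m+t/2,\qquad p_{m+1}(z_m)=p_m(z_m)+t/2,\\
t_{m+1}(z_m)=t/2,\qquad t_{m+1}(y)=t_m(y)+t/2 .
\end{gathered}
\end{equation}
Hence $0<t_m(x)\le P_m$, and $p_m(x)$ is non-decreasing in $m$.

For $u\in F$ let $\|u\|_m$ be the sum of $p_m$ over the $V$-letters of the reduced word of $u$. Since $t_m>0$, it is at most the same sum for any word representing $u$.

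\begin{lem}\label{weights}
Let $m\le n$.
\begin{enumerate}
\item If two distinct letters $x,x'$ occur among $z_m,\ldots,z_{n-1}$ and $y$ is the third letter, then $P_n-P_m\ge p_m(y)$.
\item If $(m,n]$ contains at least $jD_n$ breaks, then $P_n\ge(3/2)^jP_m$.
\item $P_n\le(2D_n+3)\min_xp_n(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The number $t_i(x)$ does not decrease before $x$ is killed. So the first $i\ge m$ with $z_i=x$ has $P_{i+1}-P_i\ge t_m(x)/2$. The same holds for $x'$, and $t_m(x)+t_m(x')=2p_m(y)$.

(2) Let $\mu_i=\min_xp_i(x)$. If all three letters occur among $z_i,\ldots,z_{i'-1}$, then
\begin{equation}\label{three}
\mu_{i'}\ge P_i/2,
\end{equation}
and so $P_{i'}\ge3P_i/2$. The word $\omega_m\ldots\omega_{n-1}$ contains $j$ disjoint subwords with $D_n$ runs each, and we apply this to each of them.

(3) Suppose $z_i=\cdots=z_{i'-1}$. The $t$-values of the two other letters both increase by $P_{i'}-P_i$ between $i$ and $i'$. Hence $P_{i'}-P_i\le2\mu_{i'}$. If $\omega_0\ldots\omega_{n-1}$ has at most $D_n$ runs, this gives $P_n\le3+2D_n\mu_n$, and $\mu_n\ge1$. Otherwise let its last $D_n$ runs start at $i$. Then $P_n\le P_i+2D_n\mu_n$, and $P_i\le2\mu_n$ by \eqref{three}.
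\end{proof}

\subsection{Diagonal elements}
For $m\ge1$, consider the homomorphism $F\to\mathbb Z/2\mathbb Z$ that vanishes on $z_{m-1}$ and equals $1$ on $a$ and on the other two $V$-letters. We say that $u\in F$ is \emph{$m$-liftable} if it lies in the kernel. Elements of $[F,F]$ are $m$-liftable, and so is $ay$ for a $V$-letter $y\ne z_{m-1}$. The next lemma restates the basic property of the substitutions of \cite{BE1,BE2}.

\begin{lem}\label{lift}
If $u$ is $m$-liftable, then $\delta^m(\pi_mu)\in G_\omega$ and
\[
|\delta^m(\pi_mu)|\le2^{m+1}\|u\|_m+10L_m .
\]
\end{lem}

\begin{proof}
Regard $ab,ac,ad$ as three symbols. We have $a=(ab)(ac)^{-1}(ad)$ and $xx'=(ax)^{-1}(ax')$. So $u$ is represented by a word $U$ in the symbols and their inverses, with at most one symbol $ax$ for each $V$-letter $x$ of $u$ and at most five further symbols. Liftability means that $(az_{m-1})^{\pm1}$ occurs in $U$ an even number of times.

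Let $y,y'$ be the letters other than $z=z_i$, and define the substitution
\[
\zeta_i:\quad ay\mapsto(ay)^2,\qquad ay'\mapsto(ay')^2,\qquad az\mapsto(ay)(az)(ay').
\]
The involution $\rho=(a,a)a$ commutes with the image of $\delta$. The wreath recursion gives
\[
\pi_i(ayay)=(ya,ay)=\delta(ay),\qquad\pi_i(ayazay')=(z,aza)a=\delta(az)\rho .
\]
Suppose $(az_i)^{\pm1}$ occurs in a word $W$ an even number of times. Then $\pi_i(\zeta_iW)=\delta(\pi_{i+1}W)$, and every symbol occurs in $\zeta_iW$ an even number of times. By induction, $\zeta_0\cdots\zeta_{m-1}U$ represents $\delta^m(\pi_mu)$. Finally, $\zeta_0\cdots\zeta_{m-1}(ax)$ consists of $2^mp_m(x)$ symbols, each of length two.
\end{proof}

\section{Growth of the first Grigorchuk group}\label{first}

In this section $\omega=(\mathbf{012})^\infty$. All the $G_m$ are then the same group $G$, with $b,c,d$ permuted. List the numbers $2^mp_m(x)$ in the order $x=z_m,z_{m+1},z_{m+2}$. They evolve by the primitive linear map $(\xi_1,\xi_2,\xi_3)\mapsto(2\xi_2,2\xi_3,\xi_1+\xi_2+\xi_3)$, whose characteristic polynomial is $X^3-X^2-2X-4$. Hence $L_m\asymp\lambda_0^m$.

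We use the following standard facts \cite[Chapter VIII]{dlH}. The group $G$ is torsion. The normal closure $K$ of $[a,b]$ has finite index in $G$, and it contains $K\times K=\{(g,g'):g,g'\in K\}$ with finite index.

For $u\in K$ put $\Delta_n(u)=\prod_{w\in\Lv_n}u\at w$. The element $(u,u)$ lies in $K\le[G,G]$ and commutes with $a$. So $\Delta_n(u)=\delta^{n-1}((u,u))$ for $n\ge1$, and Lemma \ref{lift} gives
\begin{equation}\label{diag}
|\Delta_n(u)|\le C_u\lambda_0^n,
\end{equation}
where $C_u$ depends only on $u$.

Let $N=[K,K]$. The group $K/N$ is finitely generated, abelian and torsion, so $N$ has finite index in $G$. Fix a finite symmetric generating set $\Sigma$ of $N$ that consists of non-trivial commutators of elements of $K$. For $s\in N$ and $A\subseteq\Lv_n$ write $s_A=\prod_{w\in A}s\at w\in G$.

\begin{prop}\label{patterns}
For all $n\ge0$, $s\in\Sigma$ and $A\subseteq\Lv_n$ we have $|s_A|\le C\lambda_0^n$.
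\end{prop}

\begin{proof}
Fix $k$ with $2^k>[G:N]$ and $4\cdot2^k<\lambda_0^k$. The orbits of the normal subgroup $N$ on $\Lv_k$ have equal size, and there are at most $[G:N]$ of them. So each $v\in\Lv_k$ is moved by some $x\in\Sigma$.

Let $s=[g,g']\in\Sigma$ with $g,g'\in K$. Put $u=g\at v$ and $u'=g'\at v$, both in $K$. In $[x,u]=(u^{-1})^xu$, the first factor is supported below $v\cdot x\ne v$, so it commutes with $u$ and $u'$. Therefore $[[x,u],u']=[u,u']=s\at v$, that is,
\begin{equation}\label{four}
s\at v=(x^{-1})^u\;x\;(x^{-1})^{u'}\;x^{uu'}.
\end{equation}
We choose $x,u,u'$ once for each of the finitely many pairs $(s,v)$.

For $A\subseteq\Lv_{n+k}$ and $v\in\Lv_k$ let $A(v)=\{w\in\Lv_n:wv\in A\}$. Then $s_A=\prod_{v\in\Lv_k}(s\at v)_{A(v)}$. For any $B\subseteq\Lv_n$,
\[
(s\at v)_B=(x_B^{-1})^{\Delta_n(u)}\;x_B\;(x_B^{-1})^{\Delta_n(u')}\;x_B^{\Delta_n(uu')}.
\]
Indeed, both sides fix $\Lv_n$. At a vertex of $B$ their sections agree by \eqref{four}, and at any other vertex both sections are trivial.

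Let $\Lambda_n$ be the maximum of $|s_A|$ over $s\in\Sigma$ and $A\subseteq\Lv_n$. By \eqref{diag},
\[
\Lambda_{n+k}\le4\cdot2^k\Lambda_n+C\lambda_0^n .
\]
Divide by $\lambda_0^{n+k}$. Since $4\cdot2^k/\lambda_0^k<1$, the sequence $\Lambda_n/\lambda_0^n$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For a fixed $s\in\Sigma$ the elements $s_A$, $A\subseteq\Lv_n$, are distinct. So $v_G(C\lambda_0^n)\ge2^{2^n}$ for every $n$. As $\lambda_0^{\alpha_0}=2$, this is the lower bound. The upper bound is the theorem of \cite{Bar98}, and it also follows from Proposition \ref{upper} below.
\end{proof}

The proposition also gives a converse to the contraction property of $G$.

\begin{cor}
For all $g\in G$ and $n\ge0$,
\[
|g|\le C\lambda_0^n\Big(1+\max_{v\in\Lv_n}|g_v|\Big).
\]
The quotient of $G$ by the stabilizer of $\Lv_n$ has diameter $\asymp\lambda_0^n$ for $n\ge1$.
\end{cor}

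\begin{proof}
Let $N_n=\prod_{v\in\Lv_n}N\at v$, a normal subgroup of $G$. If the level $n$ sections of $h\in N_n$ have length at most $r$, they are words of length at most $Cr$ in $\Sigma$. So $h$ is a product of at most $Cr|\Sigma|$ elements $s_A$, and $|h|\le Cr\lambda_0^n$.

Let $B'$ bound the lengths in fixed transversals of $N$ in $G$ and of $N\times N$ in $N$, and put $B=B'+1$. We construct $g^{(n)}\in gN_n$ of length at most $C\lambda_0^n$ whose level $n$ sections have length at most $B$. Take $g^{(0)}$ from the first transversal. Given $g^{(n)}$, choose $h\in N_n$ with sections in the second transversal such that $g^{(n+1)}=g^{(n)}h\in gN_{n+1}$. Then $|h|\le CB'\lambda_0^n$. The level $n+1$ sections of $g^{(n+1)}$ have length at most $(B+B'+1)/2=B$.

The first paragraph, applied to $(g^{(n)})^{-1}g$, now gives the inequality. The elements $g^{(n)}$ give the upper bound on the diameter. For the lower bound, let $s\in\Sigma$ act non-trivially on $\Lv_j$. The $2^{2^n}$ elements $s_A$ act differently on $\Lv_{n+j}$, and we apply the upper bound of Theorem \ref{A}.
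\end{proof}

\section{Main construction of short elements in Grigorchuk groups}\label{main}

The goal of this section is the following statement, for any $\omega$ that is not eventually constant.

\begin{thm}\label{lower}
For every $n$ we have $v_{G_\omega}(CD_nL_n)\ge\exp(2^n/C)$.
\end{thm}

Call a level $m\ge1$ \emph{good} if
\[
\text{(a)}\quad z_m=z_{m+1}\qquad\text{or}\qquad\text{(b)}\quad z_{m-1}\ne z_m\ne z_{m+1}\ne z_{m+2}.
\]
One of any three consecutive levels is good: if none satisfies (a), the middle one satisfies (b). For a good level $m$ put
\[
r_m=((z,z),(z,z)),\qquad\text{where }z=\pi_{m+2}(z_{m+1}).
\]
This is an involution that commutes with $a$. It will play the role of $s$.

\subsection{Elements of rigid stabilizers}
For a $V$-letter $x$, let $K(x)\le[F,F]$ be the normal closure of $[a,x]$ in $F$. For a $V$-letter $y$, let $\sigma_y$ be the endomorphism of $F$ that fixes $V$ and sends $a$ to $aya$. These are substitutions of the type introduced by Lysenok \cite{Lys}, and they are used for the same purpose in \cite[Section 7]{EZ}. They satisfy
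\begin{gather}
\sigma_y(K(x))\subseteq K(x)\cap K(y),\label{s1}\\
\pi_i(\sigma_yu)=(1,\pi_{i+1}u)\qquad\text{if }y\ne z_i\text{ and }u\in K(z_i).\label{s2}
\end{gather}
For \eqref{s1}, note that $[aya,x]$ is trivial when $x$ or $y$ is central. For \eqref{s2}, note that $\pi_i(aya)=(y,a)$. So the second coordinate of $\pi_i\sigma_y$ is $\pi_{i+1}$, and the first is a homomorphism that kills $z_i$.

\begin{lem}\label{word}
If $m$ is good, then $r_m=\pi_m(u)$ for a word $u\in K(z_{m-1})$ of length at most $C$.
\end{lem}

\begin{proof}
Let $z=z_{m+1}$, so that $\pi_{m+1}((az)^2)=(z,z)$. In case (a), choose $y\ne z$ with $z_{m-1}\in\{z,y\}$ and let $u_1=\sigma_y((az)^2)$. By \eqref{s1} and \eqref{s2}, $u=u_1u_1^a$ is as required.

In case (b) we have $\pi_m((az)^2)=(za,az)$, and hence $\pi_m((az)^4)=r_m$. If $z=z_{m-1}$, take $u=(az)^4$. Otherwise $z=z_{m-1}z_m$, and we take $u=(az)^4(az_m)^{-4}$. This word is trivial when $z_{m-1}$ is central. Moreover $\pi_m((az_m)^2)=(z_m,z_m)$, so $\pi_m((az_m)^4)=1$.
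\end{proof}

\begin{lem}\label{rigid}
Let $m\ge1$, let $m'\ge m+2$ be good, and suppose that $z_{m-1},\ldots,z_{m'-1}$ are not all equal. Then for every $w\in\Lv_{m'-m}$ the element $\delta^m(r_{m'}\at w)$ lies in $G_\omega$, and
\[
|\delta^m(r_{m'}\at w)|\le C\big(L_m+2^{m'}(P_{m'}-P_{m-1})\big).
\]
\end{lem}

\begin{proof}
Let $u_{m'}$ be the word given by Lemma \ref{word}. For $i=m'-1,\ldots,m$ let $u_i$ be $\sigma_{y_i}(u_{i+1})$ or its conjugate by $a$, according as digit number $i-m+1$ of $w$ is $1$ or $0$. By \eqref{s2}, we have $\pi_m(u_m)=r_{m'}\at w$ provided that $y_i\ne z_i$ and $u_{i+1}\in K(z_i)$ for all these $i$.

Choose $y_{m'-1}\ne z_{m'-1}$ with $z_{m'-2}\in\{z_{m'-1},y_{m'-1}\}$. Let $y_{m'-2}$ be the letter outside this pair. By \eqref{s1} the first two steps meet the conditions, and $u_{m'-2}\in K(b)\cap K(c)\cap K(d)$. All later words stay in this intersection, so any choice of the remaining $y_i\ne z_i$ is allowed.

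For $i\le m'-3$, pick two distinct letters among $z_{m-1},\ldots,z_{m'-1}$ so that the pair contains $z_{m-1}$ and $z_i$. Let $y_i$ be the third letter. By Lemma \ref{weights}(1),
\[
p_m(y_i)=p_{m-1}(y_i)\le P_{m'}-P_{m-1}.
\]
Each step doubles the number of letters $a$ and adds at most two more. So step $i$ inserts at most $C2^{m'-i}$ letters $y_i$, and
\[
\|u_m\|_m\le CP_m+C2^{m'-m}(P_{m'}-P_{m-1}).
\]
Since $u_m\in[F,F]$, Lemma \ref{lift} applies.
\end{proof}

\subsection{A forest at a break}
Let $e$ be a break. Put $\theta=az_e$, which is $e$-liftable. Define involutions
\[
x_i=\pi_e\big(\theta^{-i}z_{e-1}\theta^i\big),\qquad i=0,1,2,3 .
\]

\begin{lem}\label{forest}
For every $k\ge1$ there is a forest on the vertex set $\Lv_k$ with at least $2^k-36$ edges, each of the form $\{w,w\cdot x_i\}$ with $(x_i)_w\in\{1,a\}$.
\end{lem}

\begin{proof}
In $G_e$ we have $\theta^4=1$. So the dihedral group $\langle a,z_e\rangle$ consists of the at most eight elements $\theta^i$ and $z_e\theta^i$. As $z_e$ commutes with $z_{e-1}$, the $x_i$ are all the conjugates of $z_{e-1}$ under this group. Since $G_e=\langle a,z_{e-1},z_e\rangle$, the $x_i$ generate a normal subgroup of index at most $8$. Hence the graph on $\Lv_k$ with edges $\{w,w\cdot x_i\}$ has at most $8$ components.

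The level $k$ sections of a $V$-letter lie in $\{1,a\}$, except at the vertex $1^k$. Each $x_i$ is a word with at most $7$ $V$-letters, so at most $7$ of its level $k$ sections lie outside $\{1,a\}$. Delete the corresponding edges, at most $28$ in all. At most $36$ components remain, and we take a spanning forest.
\end{proof}

\subsection{Passing through a run}
Fix a good level $m$. We identify subsets $A$ of $\{0,\ldots,2^m-1\}$ with vectors in $\mathbb F_2^{2^m}$, and put
\[
h[A]=\prod_{v\in A}\varphi^m_v(h).
\]
The map $h\mapsto h[A]$ is a homomorphism, and $h[A]^{\delta^m(g)}=h^g[A]$. If $h^2=1$, then $h[A]\,h[A']=h[A+A']$.

A \emph{code of level $m$ and cost $\Lambda$} is a subspace $\mathcal C\le\mathbb F_2^{2^m}$ such that $r_m[A]\in G_\omega$ and $|r_m[A]|\le\Lambda$ for all $A\in\mathcal C$.

Let $e=e(m)$ be the least break with $e\ge m+2$. Put $\ell=e-m$ and $z=z_{m+1}=\cdots=z_{e-1}$. Define
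\[
q_s=\prod_{j=s}^{s+3}\varphi_j^\ell(\pi_ez),\qquad0\le s\le2^\ell-4 .
\]
The next lemma obtains the $q_s$ by moving $r_m$ along a dihedral orbit, as one moves a lamp in a lamplighter group.

\begin{lem}\label{run}
Let $\mathcal C$ be a code of level $m$ and cost $\Lambda$. Let $1\le M\le2^\ell-3$ and $A_0,\ldots,A_{M-1}\in\mathcal C$. Then $\prod_{s<M}q_s[A_s]$ lies in $G_\omega$ and has length at most $M(\Lambda+CL_m)$. Different tuples $(A_s)$ give different products.
\end{lem}

\begin{proof}
Choose a $V$-letter $y\notin\{z_m,z_{m+1}\}$. In case (a) require also $y\ne z_{m-1}$. Let $\tau_i=\pi_i(ay)$ and $\tau=\tau_m$. For $m\le i<e$ we have $\pi_i(y)=(a,y)$, and so
\[
\varphi_0(h)^{\tau_i}=\varphi_1(h),\qquad\tau_i^2=\delta(\tau_{i+1}),\qquad\varphi_1(h)^{\tau_i}=\varphi_0(h^{\tau_{i+1}}).
\]
These are the rules for adding one in binary. Hence $\varphi^\ell_j(h)^\tau=\varphi^\ell_{j+1}(h)$ for $j<2^\ell-1$.

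Next, $r_m=\delta((z,z))$ and $(z,z)^{\tau_{m+1}}=(z^a,z)=\delta(z)$. Therefore $r_m^{\tau^2}=\delta^2(\pi_{m+2}z)$. This equals $q_0$, because $\pi_{m+2}z=\varphi_0^{\ell-2}(\pi_ez)$. Thus $q_s=r_m^{\tau^{s+2}}$. With $T=\delta^m(\tau)$ we get
\[
\prod_{s<M}q_s[A_s]=T^{-2}\,r_m[A_0]\,T^{-1}\,r_m[A_1]\,T^{-1}\cdots r_m[A_{M-1}]\,T^{M+1}.
\]
In case (a) the word $ay$ is $m$-liftable, so $|T|\le CL_m$ by Lemma \ref{lift}. In case (b) we have $\ell=2$ and $M=1$, so only $T^{\pm2}$ occurs. Then $|T^2|\le CL_m$ because $(ay)^2\in[F,F]$.

The last claim holds because the indicator vectors of the sets $\{s,\ldots,s+3\}$ are linearly independent.
\end{proof}

\subsection{Extension of codes}

\begin{prop}\label{step}
Let $m$ be good, let $e=e(m)$, and let $m'=e+k$ be good, where $k\ge8$. Given a code $\mathcal C$ of level $m$ and cost $\Lambda$, there is a code $\mathcal C'$ of level $m'$ and cost $\Lambda'$ with
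\begin{align*}
\frac{\dim\mathcal C'}{2^{m'}}&\ge(1-36\cdot2^{-k})\frac{\dim\mathcal C}{2^m},\\
\frac{\Lambda'}{2^{m'}}&\le(1+4\cdot2^{-k})\frac{\Lambda}{2^m}+C\big(P_{m'}+2^k(P_{m'}-P_{m-1})\big).
\end{align*}
\end{prop}

\begin{proof}
Write $r'=r_{m'}$ and let $\mathcal E$ be the edge set of the forest in Lemma \ref{forest}. For each $f\in\mathcal E$ fix a presentation $f=\{w,w\cdot x_i\}$ as in that lemma, and call $i$ the type of $f$. Put
\[
u_f=r'\at w,\qquad\eta_f=(r'\at w)\,(r'\at(w\cdot x_i)).
\]
Since $r'$ commutes with $a$, formula \eqref{conj} shows that conjugation by $x_i$ exchanges the two factors of $\eta_f$. Hence $x_i$ and the $\eta_f$ of type $i$ generate an elementary abelian $2$-group, and
\begin{equation}\label{edge}
x_i^{u_f}=x_i\eta_f .
\end{equation}

\emph{Construction.} Let $I$ consist of the integers $0,\ldots,2^\ell-4$ and three extra indices $0',1',2'$. Thus $|I|=2^\ell$. Define
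\begin{align*}
J_s&=\{s,\ldots,s+3\},&U_{s,f}&=\delta^\ell(u_f)&&(0\le s\le2^\ell-4),\\
J_{j'}&=\{j\},&U_{j',f}&=\varphi^\ell_j(u_f)&&(j=0,1,2),
\end{align*}
and put $q_{j'}=q_0$ and $T_i=\delta^\ell(\pi_e\theta^i)$. Conjugation by $T_i$ replaces $\pi_ez$ by $x_i$ in each of the four factors of $q_s$. By \eqref{edge}, for $s\in I$ and $f$ of type $i$,
\begin{equation}\label{slot}
q_s^{T_iU_{s,f}}=q_s^{T_i}\,\eta_{s,f},\qquad\text{where }\eta_{s,f}=\prod_{j\in J_s}\varphi_j^\ell(\eta_f).
\end{equation}

Take arbitrary $A_{s,f}\in\mathcal C$ for $s\in I$ and $f\in\mathcal E$. Let $B_{s,i}\in\mathcal C$ be the sum of the $A_{s,f}$ over the edges $f$ of type $i$. Set
\begin{equation}\label{Psi}
\Psi=\prod_{i=0}^3\Bigg(\prod_{s\in I}q_s^{T_i}[B_{s,i}]\cdot\prod_{f\text{ of type }i}\ \prod_{s\in I}q_s^{T_iU_{s,f}}[A_{s,f}]\Bigg).
\end{equation}
For a fixed $i$ all the factors lie in one elementary abelian $2$-group. By \eqref{slot} and the choice of $B_{s,i}$, the terms $q_s^{T_i}$ cancel. We obtain
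\[
\Psi=\prod_{s,f}\eta_{s,f}[A_{s,f}].
\]

\emph{Dimension.} Because $r'$ commutes with $a$, the elements $\varphi_v^m\varphi_j^\ell(r'\at w)$, with $w\in\Lv_k$, are exactly the $2^{m'}$ copies of $r'$ at level $m'$. So $\Psi=r'[A']$, where $A'$ has coordinate
\[
\sum_{s,f}A_{s,f}(v)\,\mathbf 1_{J_s}(j)\,\mathbf 1_f(w)
\]
at $(v,j,w)$. The vectors $\mathbf 1_{J_s}$ are linearly independent, since the sets $J_s$ have distinct maxima. The vectors $\mathbf 1_f$ are independent, since $\mathcal E$ is a forest. Thus the linear map $(A_{s,f})\mapsto A'$ is injective. Its image $\mathcal C'$ has dimension at least $2^\ell(2^k-36)\dim\mathcal C$.

\emph{Cost.} Put $E=L_e+2^{m'}(P_{m'}-P_{m-1})$. We claim that all the elements $\delta^m(T_i)$ and $\delta^m(U_{s,f})$ lie in $G_\omega$ and have length at most $CE$.
\begin{itemize}
\item For $\delta^m(T_i)=\delta^e(\pi_e\theta^i)$, use Lemma \ref{lift}.
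\item For unprimed $s$ we have $\delta^m(U_{s,f})=\delta^e(u_f)$. Use Lemma \ref{rigid} with the levels $e,m'$.
\item For primed $s$, the element $U_{s,f}$ is a copy of $r'$ at a vertex of $\Lv_{m'-m}$. Use Lemma \ref{rigid} with the levels $m,m'$.
\end{itemize}
In the last two cases the hypothesis of Lemma \ref{rigid} holds because $e$ is a break.

Formula \eqref{Psi} consists of $|\mathcal E|+4\le2^k+4$ products over $s\in I$. Consider one of them. Its unprimed factors share the same conjugator, so by Lemma \ref{run} their product has length at most $(2^\ell-3)(\Lambda+CL_m)+CE$. Each of its three primed factors has length at most $\Lambda+CE$. As $2^\ell L_m\le L_e$, it follows that $\Psi\in G_\omega$ and
\[
|\Psi|\le(2^k+4)(2^\ell\Lambda+CE).
\]
Dividing by $2^{m'}=2^{m+\ell+k}$ gives the stated bound.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}
We may assume $n\ge3$. Write $D=D_n$ and choose a good level $m_0\in\{1,2,3\}$. By Lemmas \ref{word} and \ref{lift}, the vector $(1,\ldots,1)$ spans a code of level $m_0$ and cost $C$.

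\emph{Choice of levels.} Given a good level $m_j\le n$, let $e_j=e(m_j)$. If $e_j>n-10$, stop. Otherwise let $\nu_j$ be the number of breaks in $(e_j,n]$, and put
\[
i_j=\lfloor\nu_j/D\rfloor,\qquad\kappa_j=10+\lceil\log_2D+i_j/4\rceil,\qquad h_j=\min\{\kappa_j,n-e_j\}.
\]
Choose $k_j\in\{h_j-2,h_j-1,h_j\}$ such that $m_{j+1}=e_j+k_j$ is good. Then $k_j\ge8$ and $m_{j+1}\le n$. Apply Proposition \ref{step} and continue.

The $\nu_j$ strictly decrease, so at most $D$ steps have a given value of $i_j$. A step with $h_j<\kappa_j$ has $m_{j+1}\ge n-2$ and is the last one. Therefore
\[
\sum_j2^{-k_j}\le2^{-8}+2^{-8}\sum_{i\ge0}2^{-i/4}.
\]
Hence $\prod_j(1-36\cdot2^{-k_j})\ge1/C$ and $\prod_j(1+4\cdot2^{-k_j})\le C$.

\emph{The additive terms.} The interval $(m_{j+1},n]$ contains at least $\nu_j-\kappa_j$ breaks. As $D\ge3$, we have $(\nu_j-\kappa_j)/D\ge\frac{11}{12}i_j-5$. By Lemma \ref{weights}(2),
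\[
P_{m_{j+1}}\le C(2/3)^{11i_j/12}P_n .
\]
Consider the steps with $i_j=i$. There are at most $D$ of them, and each has $2^{k_j}\le CD2^{i/4}$. The intervals $[m_j-1,m_{j+1}]$ cover each point at most twice. So over these steps the differences $P_{m_{j+1}}-P_{m_j-1}$ add up to at most twice the largest $P_{m_{j+1}}$. Since $2^{1/4}(2/3)^{11/12}<1$, we get
\[
\sum_j\Big(P_{m_{j+1}}+2^{k_j}(P_{m_{j+1}}-P_{m_j-1})\Big)\le CDP_n\sum_{i\ge0}2^{i/4}(2/3)^{11i/12}\le CDP_n .
\]

\emph{The last run.} Let $m\le n$ be the level at which we stop. We have built a code $\mathcal C$ of level $m$ with $\dim\mathcal C\ge2^m/C$ and cost $\Lambda\le CD2^mP_n$. If $n<m+2$, the elements $r_m[A]$, $A\in\mathcal C$, prove the theorem.

Otherwise put $n'=\min\{e(m),n\}\ge n-10$ and $M=2^{n'-m}-3\ge2^{n'-m-2}$. Lemma \ref{run} gives $2^{M\dim\mathcal C}\ge\exp(2^n/C)$ distinct elements. Their lengths are at most $2^{n-m}(\Lambda+CL_m)\le CDL_n$. \qed

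\section{Applications to volume estimates of Grigorchuk groups}\label{applications}

\subsection{The upper bound}
We use the weighted contraction method of \cite{Bar98,MP,BE2}. We include the proof because we need the dependence on $D_n$.

\begin{prop}\label{upper}
For every $n$ we have $\log v_{G_\omega}(L_n)\le C2^n\log D_n$.
\end{prop}

\begin{proof}
The wreath recursion at level $m$ assigns to $u\in F$ two sections $u_0,u_1\in F$. Let $t=t_m(z_m)$. We claim that
\begin{equation}\label{contract}
\|u_0\|_{m+1}+\|u_1\|_{m+1}\le\|u\|_m+t .
\end{equation}
Give $a$ the weight $t/2$ and each $V$-letter $x$ the weight $p_{m+1}(x)-t/2$. By \eqref{slack}, $t_{m+1}(x)\ge t/2$ for all $x$. So these weights are non-negative and satisfy the triangle inequality on $V$, and reducing a word does not increase its weight.

A $V$-letter $x$ of $u$ contributes $x$ to one section and $\omega_m(x)$ to the other. By \eqref{slack}, these have total weight $p_m(x)$. In a reduced word the number of $V$-letters exceeds the number of letters $a$ by at most one. So $\|u_i\|_{m+1}$ is at most the weight of $u_i$ plus $t/2$. This proves \eqref{contract}.

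Let $u$ be a word of length at most $L_n$. Iterating \eqref{contract},
\[
\sum_{v\in\Lv_n}\|u_v\|_n\le L_n+\sum_{m<n}2^mP_m\le2^{n+1}P_n .
\]
By the triangle inequality, the two larger values of $p_n$ are at least $P_n/4$. So the two heavier $V$-letters occur at most $8\cdot2^n$ times in the reduced words $u_v$ altogether. By Lemma \ref{weights}(3), the lightest one occurs at most $(4D_n+6)2^n$ times.

List the $V$-letters of the words $u_v$ in order, ending each word with a separator. This string has length at most $(4D_n+15)2^n$, and at most $9\cdot2^n$ of its entries differ from the lightest letter. There are at most $\exp(C2^n\log D_n)$ such strings. The element $\pi_0(u)$ is determined by the string, by whether each $u_v$ begins or ends with $a$, and by the action on $\Lv_n$. The last two items have at most $8^{2^n}$ possibilities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
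The function $\log v_{G_\omega}$ is subadditive on the integers. So Theorem \ref{lower} gives $\log v_{G_\omega}(L_n)\ge2^n/(CD_n)$. The upper bound is Proposition \ref{upper}.
\end{proof}

\subsection{Volume exponents and prescribed growth}
Since $D_n\le n+3$ and $2\le L_{n+1}/L_n\le3$, Theorem \ref{B} has the following immediate consequence.

\begin{cor}\label{exponents}
For every $\omega$ that is not eventually constant,
\[
\liminf_{R\to\infty}\frac{\log\log v_{G_\omega}(R)}{\log R}=\liminf_{n\to\infty}\frac{n\log2}{\log L_n},
\]
and the same holds for the upper limits.
\end{cor}

\begin{proof}[Proof of Theorem \ref{C}]
Here $D_n\le q$. Each $M_i$ has positive diagonal and one positive column, and the column is different for the three letters. So $M_{\omega_0}\cdots M_{\omega_{q-1}}$ is a positive matrix, and $L_n\asymp\lambda^{n/q}$ by the Perron--Frobenius theorem. Thus $\log v_{G_\omega}(L_n)\asymp2^n\asymp L_n^\alpha$.
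\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
We choose $\omega$ in the manner of \cite{BE2}. For large $n$ let $R_n=\inf\{R:\log f(R)\ge2^n\}$. The hypothesis gives $2R_n\le R_{n+1}\le\lambda_0R_n$. So $Q_n=R_n/2^n$ is non-decreasing and $Q_{n+1}\le(\lambda_0/2)Q_n$. It tends to infinity because $\log f(R)=o(R)$. Extend $Q_n$ to small $n$ as a constant.

Build $\omega$ from blocks of length three. At a position $n$ divisible by $3$, append $\mathbf{012}$ if $P_n\le Q_n$ and $\mathbf{222}$ otherwise. We check that $P_n\asymp Q_n$.

By \eqref{slack}, $P_n$ grows by a factor at most $(3/2)^3$ along a block, and at most $2$ along a run. Hence $P_n\le CQ_n$. At the start of a block $\mathbf{222}$ we have $P_n>Q_n$. So if a maximal sequence of blocks $\mathbf{012}$ starts at $m$, then $P_m\ge Q_m/C$. The positive matrix $M_{\mathbf 0}M_{\mathbf 1}M_{\mathbf 2}$ has spectral radius $\lambda_0^3$. Along this sequence we therefore have
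\[
P_{m+3i}\ge(\lambda_0/2)^{3i}P_m/C\ge Q_{m+3i}/C .
\]

Since $Q_n\to\infty$, the block $\mathbf{012}$ is used infinitely often, and $G_\omega$ is torsion. The runs of $\omega$ follow the cyclic order $\mathbf 0,\mathbf 1,\mathbf 2$, so $D_n=3$. By Theorem \ref{B}, $\log v_{G_\omega}(L_n)\asymp2^n$, and $L_n\asymp R_n$. Together with $2\le R_{n+1}/R_n\le\lambda_0$, this gives $v_{G_\omega}\simeq f$.
\end{proof}

\section{Final remarks and questions}

\subsection{On strings with unbounded $D_n$}
For these strings the two bounds in Theorem \ref{B} do not match, and we have not determined the equivalence class of the growth function. The gap is small for a typical string. If the letters are independent and uniform, then $D_n=O(\log n)$ almost surely, by the Borel--Cantelli lemma.

The gap is largest for strings such as $(\mathbf{01})^\infty$. There $L_n\asymp n2^n$ and $D_n\asymp n$, so for large $R$
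\[
\exp\Big(\frac{R}{C\log^2R}\Big)\le v_{G_\omega}(R)\le\exp\Big(\frac{CR\log\log R}{\log R}\Big).
\]
Erschler \cite{Ers} proved the bounds $\exp(R/\log^{2+\epsilon}R)$ and $\exp(R/\log^{1-\epsilon}R)$ for this group. (The introduction of \cite{EZ} quotes the first exponent as $1+\epsilon$.)

\begin{ques}
Does $\log v_{G_\omega}(L_n)\asymp2^n$ hold for every $\omega$ that is not eventually constant? In particular, is the growth of $G_{(\mathbf{01})^\infty}$ equivalent to $\exp(R/\log R)$?
\end{ques}

\subsection{Other branch groups}
Let $\Gamma$ be a finitely generated, level transitive group of automorphisms of the $p$-ary tree. Suppose that it is regular branch over a normal subgroup $K$, and that $[K,K]$ has finite index in $\Gamma$. Suppose also that for some $\lambda>p$ the diagonal elements satisfy $|\Delta_n(u)|\le C_u\lambda^n$ for all $u\in K$. The proof of Proposition \ref{patterns} then applies with $2$ replaced by $p$. It gives $v_\Gamma(R)\ge\exp(R^{\log p/\log\lambda}/C_\Gamma)$.

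\subsection{The Poisson boundary}
The main theorem of \cite{EZ} also provides measures on $G$ with finite entropy, non-trivial Poisson boundary and tails $O(r^{-\alpha_0+\epsilon})$. Our argument produces no such measures, and we do not improve that part of their theorem.

\end{document}
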